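\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\X}{\mathcal X}
\newcommand{\1}{\mathbf 1}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{\bf Finite time blowup for the reaction-diffusion system of a single reversible mass action reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} This paper deals with the global existence problem for the reaction-diffusion system of one reversible chemical reaction with mass action kinetics. We show that classical solutions can blow up in finite time in dimension three. The two rate constants and all diffusion coefficients are positive constants, the boundary is impermeable, mass is conserved and entropy is dissipated. Blowup takes place with a self-similar profile at one point, which can be prescribed in any smooth bounded domain. Thus the restrictions on the order or on the diffusion coefficients in the known global existence theorems cannot both be removed, even for a single reaction.

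\section{Introduction}

A reversible reaction in a closed, well stirred vessel moves monotonically towards equilibrium. Diffusion alone flattens every concentration. It is natural to expect that the two processes together keep all concentrations bounded. However, when the species diffuse at different rates there is in general no maximum principle, and the physical a priori estimates control only integrals of the solution.

Let $\Omega\subset\R^n$ be a smooth bounded domain. Consider the reaction
\begin{equation}\label{reaction}
a_1A_1+\dots+a_NA_N\rightleftharpoons b_1A_1+\dots+b_NA_N,
\end{equation}
where $a_i,b_i$ are nonnegative integers. The concentrations satisfy
\begin{equation}\label{system}
\left\{\begin{array}{ll}
\partial_tu_i-D_i\Delta u_i=f_i(u):=(b_i-a_i)\Big(k_+\prod_ju_j^{a_j}-k_-\prod_ju_j^{b_j}\Big),&x\in\Omega,\ t>0,\\
\partial_{\mathbf n}u_i=0,&x\in\partial\Omega,\ t>0,\\
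u(x,0)=u_0(x),&x\in\Omega,
\end{array}\right.
\end{equation}
with constants $D_i,k_\pm>0$. Positive data give positive solutions. If $u^*$ is a positive zero of $f$, the entropy $\sum_i\int_\Omega u_i(\log(u_i/u_i^*)-1)$ is nonincreasing. If $\sum a_i=\sum b_i$, the mass $\sum_i\int_\Omega u_i$ is constant.

\begin{definition}[Blowup time and point]
A classical solution on $\overline\Omega\times[0,T)$ blows up at time $T$ at the point $x_0\in\overline\Omega$ if it is unbounded in every neighborhood of $(x_0,T)$.
\end{definition}

The following question is a standard open problem of the subject; see the survey of Pierre \cite{Pierre} and the introduction of Fischer \cite{Fischer}.

\medskip
{\bf Problem ($P$).} {\it Given a reaction \eqref{reaction}, positive constants $D_i,k_\pm$ and smooth positive initial data, does the classical solution of \eqref{system} exist for all time?}
\medskip

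Fischer \cite{Fischer} proved that global renormalized solutions always exist. For classical solutions, the answer is positive in every dimension if the reaction is at most quadratic. This is due, in various settings, to Kanel \cite{Kanel}, Caputo, Goudon and Vasseur \cite{CGV}, Souplet \cite{Souplet}, and Fellner, Morgan and Tang \cite{FMT}; see also \cite{BDD}. It is positive for cubic reactions when $n=1$ \cite{GV,STY}, and for any order when the $D_i$ are close enough to each other \cite{CDF}. Recently, Agresti, Kniely and Tang \cite{AKT} obtained global classical solutions of entropy dissipating systems by adding a transport noise.

Our main result answers Problem ($P$) in the negative, in the physical dimension.

\begin{theorem}\label{main}
There exist integers $J$ and $m_0$ such that for every integer $m\ge m_0$ one can find a reaction
\begin{equation}\label{ours}
aS+\sum_{j=1}^Jc_jC_j+(J+2)Q\ \rightleftharpoons\ (a+1)S+\sum_{j=1}^J(c_j+1)C_j+P,
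\end{equation}
with positive integers $a,c_j$ and with $m$ molecules on each side, and positive constants $D_i,k_\pm$, for which the following holds with $\alpha=1/(m-1)$.

Let $\Omega\subset\R^3$ be a smooth bounded domain, let $B(x_0,\varrho)\subset\Omega$, and let $\psi_0\in C^\infty(\overline\Omega)^N$ be positive. For every sufficiently small $T>0$ there is $u_0\in C^\infty(\overline\Omega)^N$, with
\begin{equation}\label{data}
0\le u_{0,i}-\psi_{0,i}\le C|x-x_0|^{-2\alpha}\1_{B(x_0,\varrho)},
\end{equation}
such that the solution of \eqref{system} blows up at time $T$, and $x_0$ is its only blowup point. Moreover,
\begin{equation}\label{asym}
\sup_{x\in\Omega}\Big|(T-t)^\alpha u(x,t)-\Phi\Big(\frac{x-x_0}{\sqrt{T-t}}\Big)\Big|\to0\quad\text{as }t\to T.
\end{equation}
The constant $C$ and the positive profile $\Phi$ depend only on the reaction and on $D_i,k_\pm$.
\end{theorem}

By \eqref{data}, blowup occurs for data arbitrarily close to any positive equilibrium in $L^p(\Omega)$, $p<3(m-1)/2$. Adding dummy variables gives blowup in product domains of every dimension $n\ge4$. We point out the limits of the theorem. The order $m$ is large and not explicit, the diffusion coefficients are far apart, and we do not claim that the blowup data form an open set. The species $S$ and $C_j$ occur on both sides of \eqref{ours}, and our proof does not cover reactions without such species.

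Blowup in systems with dissipation of mass was discovered by Pierre and Schmitt \cite{PS97,PS23}. They start from explicit self-similar functions and then build nonlinearities to fit them. Their examples are not of the form \eqref{system}, and this approach is not available here. With one reaction, all equations share one scalar rate, which is a difference of two monomials. Only finitely many numbers are at our disposal.

\medskip
We now outline the proof. Lin and Zaag \cite{LZ} force a heat equation to blow up at a given point by confining the solution to a set around a prescribed profile. All conditions defining this set reproduce themselves, apart from finitely many, and these are met by a topological argument on finitely many parameters. A cut-off separates the blowup region from the regular region. This scheme goes back to Bricmont and Kupiainen \cite{BK}, Merle and Zaag \cite{MZ}, and Mahmoudi, Nouaili and Zaag \cite{MNZ}. Our first step resembles it, and our second step uses its cut-off and its reduction to finitely many parameters.

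In the first step, the prescribed object is the reaction rate, and the parameters are four of the \emph{diffusion coefficients}. Write $\jy=(1+|y|^2)^{1/2}$ and $D={\rm diag}(D_i)$.

\begin{proposition}\label{profile}
There is $J$ such that, for all large $m$, there are a reaction \eqref{ours} with $m$ molecules on each side, positive constants $D_i,k_\pm$, and a smooth solution $\Phi$ of
\begin{equation}\label{prof}
-D\Delta\Phi+\tfrac12y\cdot\nabla\Phi+\alpha\Phi=f(\Phi)\ \text{ in }\R^3,\qquad c\jy^{-2\alpha}\le\Phi_i\le C\jy^{-2\alpha},
\end{equation}
where $c,C>0$ depend on $m$.
\end{proposition}

All species must grow, although the reaction can only produce $Q$ by consuming the others. A nonradial geometry makes this possible.

\smallskip
$\bullet$ The autocatalyst $S$ diffuses very slowly. Its profile jumps from $1$ to the equilibrium value $2$ across a front that closes in on the blowup point. This is a spontaneous ignition wave in the sense of Zeldovich \cite{Zel}. To leading order, the front is an ellipsoid.

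$\bullet$ The species $C_j$ select an ellipsoid that is not a sphere, and deform it into a surface that is not an ellipsoid. The exceptional role of ellipsoids in diffusion problems is classical; see Ham \cite{Ham}.

$\bullet$ The deformed front leaves behind a concentration of $P$ that depends on the direction. There, equilibrium keeps the product $SP$ nearly constant. As diffusion evens out $P$, the convexity of $1/P$ lowers the mean of $S$. Hence the reaction runs backwards on average.

$\bullet$ The species $Q$ diffuses so fast that it collects more from this weak backward reaction than it loses at the front.
\smallskip

In the second step, we show that the solution $\bar u(x,t)=(T-t)^{-\alpha}\Phi(x/\sqrt{T-t})$ is linearly stable under perturbations of the equation, once finitely many parameters in the initial data are adjusted.

\begin{theorem}\label{stab}
There exist $\vartheta\in(0,\alpha/2)$, $C>0$ and a finite-dimensional space $\mathcal H\subset C_c^\infty(\R^3)^N$ with the following property. Let $T\in(0,1)$, $\tau=T-t$, and let $h\in C([0,T);C_0(\R^3)^N)$ satisfy $\|h\|_*:=\sup\tau^{1+\vartheta}|h|<\infty$. Then
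\[
\varphi_t-D\Delta\varphi=f'(\bar u)\varphi+h
\]
has a mild solution, depending linearly on $h$, such that $\varphi(\sqrt T\,\cdot,0)\in\mathcal H$ and
\[
\|\varphi\|_{**}:=\sup\tau^\vartheta\big(|\varphi|+\sqrt\tau|\nabla\varphi|\big)\le C\|h\|_*.
\]
\end{theorem}

Section 2 proves Proposition \ref{profile}, and Section 3 proves Theorem \ref{stab}. In Section 4 we combine them by a cut-off argument to obtain Theorem \ref{main}.

\section{Constructing a blowup solution with a prescribed front}

\subsection{Formulation of the problem and preliminary lemmas}

Let $m\ge5$ and $\alpha=1/(m-1)$. Put
\[
L_d=-d\Delta+\tfrac12y\cdot\nabla+\alpha,\qquad w=\jy^{-2\alpha},\qquad
\gamma_d=(4\pi d)^{-3/2}e^{-|y|^2/4d},\qquad \bar r(d)=\int r\gamma_d\,dy.
\]
Let $\X_k$ be the space of continuous functions of $(y_1^2,\,y_2^2+y_3^2)$ with $\|U\|_k=\sup\jy^{2k}|U|<\infty$. We write $U^{(2)}$ for the quadratic term in the Taylor expansion at $0$. It belongs to the plane $\mathcal Q$ spanned by $y_1^2$ and $y_2^2+y_3^2$. All spatial cut-off functions are smooth and radial.

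In this section the blowup time is $0$ and $\tau=-t$. We return to the original variables by
\[
U^\flat(x,\tau)=\tau^{-k}U(x/\sqrt\tau),
\]
with $k=\alpha$ for concentrations and $k=1+\alpha$ for rates. For $r\in\X_{1+\alpha}$ and $d\ge0$, the unique bounded solution $U=L_d^{-1}r$ of $L_dU=r$ is given by
\begin{equation}\label{duh}
U^\flat(\cdot,\tau)=\int_\tau^\infty e^{d(\tau'-\tau)\Delta}r^\flat(\cdot,\tau')\,d\tau'.
\end{equation}
It satisfies $(\partial_t-d\Delta)U^\flat=r^\flat$. Since $L_0w=\alpha\jy^{-2-2\alpha}$, we have
\begin{equation}\label{L0}
\|L_0^{-1}r\|_\alpha\le\alpha^{-1}\|r\|_{1+\alpha}.
\end{equation}
Our unknown is the rate $r$, and we will have $\Phi_i=(b_i-a_i)L_{D_i}^{-1}r$.

We first describe the limit $\alpha=0$. For $\Lambda>1$ and $\omega\in\Sp$, let
\[
q(y)=y_1^2+\frac{y_2^2+y_3^2}{\Lambda},\qquad H(\omega)=\big(\omega_1^2+\Lambda(\omega_2^2+\omega_3^2)\big)^{1/2}.
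\]
Thus $H$ is the support function of $\{q\le1\}$. The prescribed profile of $S$ and the prescribed rate are
\[
\sigma_*=1+\1_{\{q>1\}},\qquad r_*=\tfrac12y\cdot\nabla\sigma_*.
\]
The latter is the positive measure $\frac d{ds}\1_{\{q<s\}}|_{s=1}$.

\begin{lemma}\label{ell}
For $d>0$, the equation $-d\Delta\phi+\frac12y\cdot\nabla\phi=r_*/\bar r_*(d)-1$ has a unique continuous solution $\phi_d$ of polynomial growth with $\phi_d(0)=0$. For $q(y)<1$,
\begin{equation}\label{plane}
\phi_d(y)=\int_{\Sp}h_0\Big(\frac{y\cdot\omega}{\sqrt d}\Big)\,\pi_d(d\omega).
\end{equation}
Here $\pi_d$ is the probability measure proportional to $e^{-H(\omega)^2/4d}d\omega$, and $h_0(\xi)=\xi^2/2+\xi^4/24+\cdots$ solves $h_0''-\frac12\xi h_0'=1$, $h_0(0)=h_0'(0)=0$.
\end{lemma}

\begin{proof}
Uniqueness holds because the kernel of the Ornstein--Uhlenbeck operator in $L^2(\gamma_d)$ consists of constants. The plane $y\cdot\omega=\xi$ cuts $\{q<s\}$ in a set of area $\pi\Lambda H^{-1}(s-\xi^2/H^2)_+$. So the Radon transform of $r_*$ is $\pi\Lambda H^{-1}\1_{\{|\xi|<H\}}$. Radon's inversion formula gives, in distributions,
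\[
r_*=\int_{\Sp}g_\omega(y\cdot\omega)\,d\omega,\qquad g_\omega=-\frac{\Lambda}{8\pi H}\big(\1_{\{|\xi|<H\}}\big)''.
\]
Let $\gamma(\xi)=(4\pi d)^{-1/2}e^{-\xi^2/4d}$. Then $\bar g_\omega:=\langle g_\omega,\gamma\rangle=\Lambda\gamma(H)/(8\pi d)$ and $\int\bar g_\omega\,d\omega=\bar r_*(d)$. Define an even function $F_\omega$ by $F_\omega(0)=0$ and
\[
F_\omega'(\xi)=\frac1{d\,\gamma(\xi)}\int_\xi^\infty(g_\omega-\bar g_\omega)\gamma .
\]
It solves $-dF_\omega''+\frac12\xi F_\omega'=g_\omega-\bar g_\omega$. It has bounded jumps at $\pm H$, grows logarithmically, and equals $\bar g_\omega h_0(\xi/\sqrt d)$ for $|\xi|<H$. Hence $\phi_d=\bar r_*(d)^{-1}\int F_\omega(y\cdot\omega)\,d\omega$ is a solution. It is continuous because $\{\omega:|y\cdot\omega|=H(\omega)\}$ is a null set for each $y$. If $q(y)<1$, then $|y\cdot\omega|<H(\omega)$ for all $\omega$, which gives \eqref{plane}.
\end{proof}

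The deformation of the front will be described by the $2$-homogeneous function
\[
\mathcal I\phi(x)=2q(x)\int_0^1(\phi-\phi^{(2)})\Big(\frac{\lambda x}{\sqrt{q(x)}}\Big)\frac{d\lambda}{\lambda^3}.
\]

\begin{lemma}[Choice of the species $C_j$]\label{clocks}
Let $Z(d)=\phi_d^{(2)}-q\in\mathcal Q$. There exist $\Lambda>1$, $J\ge2$, positive numbers $d_j^*,\beta_j$ $(1\le j\le J)$ with $\sum\beta_j=1$, and a spherical harmonic $\Upsilon$ of degree $l\ge3$, such that $Z'(d_1^*),Z'(d_2^*)$ are linearly independent and $\phi_*=\sum\beta_j\phi_{d_j^*}$ satisfies
\begin{equation}\label{nonquad}
\phi_*^{(2)}=q,\qquad \int_{\Sp}\Upsilon\,\mathcal I\phi_*\,d\omega\ne0.
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=Z_1y_1^2+Z_2(y_2^2+y_3^2)/\Lambda$ and $k=(\Lambda-1)/(4d)$. Under $\pi_d$, the variable $z=1-\omega_1^2$ has density proportional to $e^{-kz}(1-z)^{-1/2}$ on $(0,1)$. Let $\bar z$ be its mean. By \eqref{plane} and Laplace's method,
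\[
Z_1=\frac{1-\bar z}{2d}-1,\qquad Z_2=\frac\Lambda{\Lambda-1}k\bar z-1,\qquad k\bar z=1+\frac1{2k}+O(k^{-2})\quad(k\to\infty).
\]
Fix $\Lambda$ so large that $Z_1(1)<0<Z_2(1)$. Suppose that $e_1Z_1(d)+e_2Z_2(d)\ge0$ for all $d$. Letting $d\to0$ gives $e_1\ge0$, and letting $d\to\infty$ gives $e_1+e_2\le0$. Then $d=1$ gives $e_1=e_2=0$. Therefore the convex cone generated by the $Z(d)$ is all of $\mathcal Q$. Also, the curve $Z$ lies in no affine line, so we can choose $d_1^*,d_2^*$.

The function $1/q$ is not a polynomial on $\Sp$. Choose $\Upsilon$ of degree $l\ge3$ with $\int_{\Sp}\Upsilon/q\ne0$, and set $\mathcal N(d)=\int_{\Sp}\Upsilon\,\mathcal I\phi_d$. As $d\to\infty$, \eqref{plane} gives
\[
Z(d)=-q+\frac{|y|^2}{6d}+O(d^{-2}),\qquad \mathcal N(d)=\frac1{120d^2}\int_{\Sp}\frac\Upsilon q+O(d^{-3}).
\]
Since $q$ and $|y|^2$ span $\mathcal Q$, $\mathcal N$ is not a linear function of $Z$. Thus there is a finite signed combination with $\sum\beta_j'Z(d_j^*)=0$ and $\sum\beta_j'\mathcal N(d_j^*)\ne0$. By the cone property, we can enlarge the list of the $d_j^*$ so that $\sum\beta_jZ(d_j^*)=0$ with all $\beta_j>0$. We add a small multiple of $\beta'$ to $\beta$ if necessary, and normalize.
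\end{proof}

These objects are now fixed. Set $\rho_0=2\sqrt\Lambda$, $B=B(0,2\rho_0)$, $\tau_1=(4\rho_0)^{-2}$, and
\[
\Sigma=\{\tau>0,\ 1<|x|^2+\tau<6\},\qquad \Sigma'=\{1<|x|<2,\ 0<\tau<\tau_1\}.
\]
Let $\chi$ be a cut-off equal to $1$ on $B(0,3\rho_0)$ and supported in $B(0,4\rho_0)$. We write
\[
\wt U=U-U(0)w.
\]

\begin{lemma}\label{lin}
There are $K\ge1$ and $C$, independent of $m$ and $d>0$, such that the following holds. Let $r\in\X_{1+\alpha}$ be of the form $r=L_0g_0+g$, with $g_0$ supported in $\overline B$ and
\[
\|g_0\|_{L^6}+\|g^\flat\|_{L^6(\Sigma)}+\sup_{|y|\le1/2}|r|\le A.
\]
Then $U=L_d^{-1}r$ satisfies
\begin{multline*}
\alpha|U(0)|+\Big|U(0)-\frac{\bar r(d)}\alpha\Big|+\|\wt U^\flat\|_{C^{1/2}(\overline\Sigma)}\\
+\|\partial_t\wt U^\flat\|_{L^6(\Sigma)}+\|\wt U^\flat\|_{W^{2,1}_6(\Sigma')}\le C(d+d^{-1})^KA.
\end{multline*}
For $1<\kappa<2$, we also have $|\wt U|\le C_\kappa(d+d^{-1})^KA|y|^\kappa$ on $B$.
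\end{lemma}

\begin{proof}
Call a quantity controlled if it is at most $CA$ times a fixed power of $d+d^{-1}$. Since $L_0g_0={\rm div}(yg_0/2)+(\alpha-\frac32)g_0$, the function $U_1=\chi(-d\Delta)^{-1}L_0g_0$ is controlled in $W^{1,6}\subset C^{1/2}$. Moreover $U_1^\flat=0$ on $\Sigma'$. The difference $U_2=U-U_1$ solves $L_dU_2=g_2$, with $g_2^\flat$ controlled in $L^6(\Sigma)$.

Represent $U_2^\flat$ by \eqref{duh}, and split the source into the shells $|x|^2+\tau\sim4^k$, $k\in\mathbb Z$. By homogeneity, its $L^1$ norm on the $k$th shell is a controlled multiple of $2^{k(3-2\alpha)}$. For the finitely many shells near $\Sigma$ we use the $L^6$ estimates for the heat equation. For the others we use
\[
|\nabla^i\partial_t^j\gamma_{dt}(x)|\le C(d+d^{-1})^{K}(|x|^2+t)^{-(3+i+2j)/2},\qquad i+2j\le2.
\]
If $i+2j\ge1$, the resulting series converges uniformly in $\alpha$. Thus $\nabla U_2^\flat$, $\nabla^2U_2^\flat$ and $\partial_tU_2^\flat$ are controlled in $L^6$ on $\Sigma$, and likewise on any fixed shell. By the parabolic Sobolev embedding, the $C^{1/2}$ seminorm of $U^\flat$ on $\Sigma$ is controlled. As $U^\flat(0,\tau)=\tau^{-\alpha}U(0)$, this controls $\alpha U(0)$. The derivatives of $w^\flat$ are $O(\alpha)$ on $\Sigma$, and $\wt U^\flat(0,\tau)=0$. The three bounds on $\wt U^\flat$ follow.

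In particular, $|U-U(0)|$ is at most a controlled multiple of $\log(2+|y|)$. Together with $\bar r(d)=\alpha\int U\gamma_d$, this controls $U(0)-\bar r(d)/\alpha$. Finally, $d\Delta U=\frac12y\cdot\nabla U+\alpha U-r$. Two applications of the interior $L^p$ estimates control $U-U(0)$ near $0$, first in $W^{2,6}$ and then in every $W^{2,p}$, $p<\infty$. Since $U$ is even, the last assertion follows.
\end{proof}

In particular, for fixed $m$ and $d>0$, the operator $L_d^{-1}:\X_{1+\alpha}\to\X_\alpha$ is compact. By compactness and uniqueness, $L_d^{-1}r$ is jointly continuous in $(d,r)$.

\begin{definition}[Trapping set]\label{K}
For $\delta\in(0,1)$, let $\mathcal K=\mathcal K(m,\delta)$ be the set of all $r\in\X_{1+\alpha}$ such that

(i) $\|r\|_{1+\alpha}\le4^m$, and $|r|\le\sqrt\alpha$ for $|y|\le1/2$;

(ii) $\|L_0^{-1}r-\sigma_*\|_{L^6(B)}\le\delta$;

(iii) $\|r^\flat\|_{L^6(\Sp\times(0,\rho_0^{-2}))}\le\delta$.
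\end{definition}

This set is closed, bounded and convex. For large $m$ it contains $L_0(w\sigma)$, where $\sigma$ is a suitable mollification of $\sigma_*$. Lemma \ref{lin} applies to all $r\in\mathcal K$ with $A=C$: take for $g_0$ the product of $L_0^{-1}r$ and a cut-off equal to $1$ on $B(0,\rho_0)$ and supported in $B$.

Let $\chi_0$ be a cut-off equal to $1$ for $|y|\le1/4$ and supported in $|y|<1/2$. For $r\in\mathcal K$ put
\[
U=L_d^{-1}r,\qquad U^o=L_d^{-1}((1-\chi_0)r),\qquad \phi[r,d]=\frac{U^o-U^o(0)}{\alpha U(0)}.
\]
For $d$ in a compact subset of $(0,\infty)$, Lemma \ref{lin} applied to $\chi_0r$ gives
\begin{equation}\label{inner}
|U-U(0)-(U^o-U^o(0))|\le C_\kappa\sqrt\alpha\,|y|^\kappa\quad\text{on }B.
\end{equation}

\begin{lemma}\label{conv}
Along any sequence with $m\to\infty$, $\delta\to0$, $d\to d_*>0$ and $r\in\mathcal K(m,\delta)$, we have $\alpha U(0)\to\bar r_*(d_*)>0$. Moreover, $\phi[r,d]\to\phi_{d_*}$ uniformly on $B$ and in $C^3(B(0,1/8))$.
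\end{lemma}

\begin{proof}
By (ii) and (iii), $r\to r_*$ in distributions and $\bar r(d)\to\bar r_*(d_*)$. Lemma \ref{lin} gives the first claim. It also shows that the functions $U-U(0)$ are locally equicontinuous, with uniformly logarithmic growth. By Lemma \ref{ell}, every limit point equals $\bar r_*(d_*)\phi_{d_*}$. We conclude by \eqref{inner} and interior regularity, since $L_dU^o=0$ for $|y|<1/4$.
\end{proof}

\subsection{Proof of Proposition \ref{profile}}

The proof has five steps. We choose small numbers $\varepsilon,\delta_0,\delta,\eta,1/m,d_0$ in this order, each small in terms of the preceding ones. Constants $c,C$ and the symbol $O(\cdot)$ do not depend on them unless this is indicated. The symbol $o(1)$ refers to $m\to\infty$. All estimates are uniform on the set $\mathcal K\times\mathcal P$ defined below.

\medskip
{\bf Step 1. Preparation of the parameters}
\medskip

Set
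\begin{gather*}
c_j=\lfloor\eta\beta_j/\alpha\rfloor,\qquad \nu=J+2,\qquad a=m-\nu-\sum c_j,\qquad \mu=\alpha(a-1)=1-\eta+O(\alpha),\\
\kappa=2-\eta,\qquad \kappa'=2-\tfrac32\eta,\qquad \ell=\log m,\qquad M=\ell^{2K+5}.
\end{gather*}
Note that $2\mu<\kappa'<\kappa<2$. Let $d_j=d_j^*$ for $j\ge3$. By Lemma \ref{clocks} and the inverse function theorem, for small $\theta\in\mathcal Q$ the equation $\sum\beta_jZ(d_j)=\theta$ determines $(d_1,d_2)$ near $(d_1^*,d_2^*)$. Our parameters are
\[
(\theta,d_P,d_Q)\in\mathcal P:=\{|\theta|\le\delta_0\}\times[\ell^{-2},\eta^2]\times[\eta^2,M^{16}].
\]
Given these and $r\in\mathcal K$, let $U_i=L_{d_i}^{-1}r$ for $i\in\{1,\dots,J,P,Q\}$, and
\[
\phi=\sum\beta_j\phi[r,d_j],\qquad\Theta=\phi^{(2)}-q.
\]
By Lemma \ref{conv}, we can choose $\delta_0$ and then $\delta$ so that, for large $m$,
\begin{equation}\label{theta}
c\le\alpha U_j(0)\le C,\qquad|\Theta-\theta|\le\delta_0,\qquad|\phi-\Theta-\phi_*|\le\varepsilon|y|^3\ \text{ on }B.
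\end{equation}
Define
\begin{gather*}
\wh C_j=\frac{U_j}{U_j(0)}=w+\frac{\wt U_j}{U_j(0)},\qquad \wh P=w+\frac{\wt U_P}M,\qquad\wh Q=w-\frac{\wt U_Q}{\sqrt m},\\
V=e^{-\eta\chi\Theta}\,\wh Q^\nu\prod\wh C_j^{c_j},\qquad E=\frac{2\wh Q^\nu}{\wh P\prod\wh C_j},\qquad F(y,S)=2\alpha VS^a\Big(1-\frac SE\Big).
\end{gather*}
We form $E^\flat$ with $k=\alpha$ and $V^\flat$ with $k=1-\mu$. By Lemma \ref{lin}, on $\Sigma$,
\begin{equation}\label{hats}
\wh C_j^\flat=1+O(\alpha),\qquad\wh Q^\flat=1+O(m^{-2/5}),\qquad\wh P^\flat=1+\frac{\wt U_P^\flat}M+O(\alpha)=1+O(\ell^{-5}).
\end{equation}
These bounds hold in $C^{1/2}(\overline\Sigma)$, and for the time derivatives in $L^6(\Sigma)$. By homogeneity, $\wh C_j,\wh P,\wh Q$ lie between $w/2$ and $2w$. Since $c_j\alpha\le1$, we obtain
\begin{equation}\label{far}
c\le V^\flat\le C\ \text{ on }\Sigma,\qquad\|E^\flat-2\|_{C^{1/2}(\overline\Sigma)}+\|\partial_tE^\flat\|_{L^6(\Sigma)}\le\ell^{-4}.
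\end{equation}
By \eqref{inner}, $c_j\log\wh C_j=\eta\beta_j\phi[r,d_j]+o(1)|y|^\kappa$ on $B$. Hence \eqref{theta} and the last assertion of Lemma \ref{lin} give
\begin{equation}\label{near}
V=1+\eta\phi_*+O(\varepsilon\eta)|y|^3+o(1)|y|^\kappa,\qquad E=2+o(1)|y|^\kappa\qquad\text{on }B.
\end{equation}

We look for a positive $S$ with $L_{d_0}S=F(\cdot,S)=r$, and such that
\begin{equation}\label{finite}
\Theta=0,\qquad U_P(0)=M,\qquad U_Q(0)=-\sqrt m.
\end{equation}
Under \eqref{finite}, $F$ is exactly a mass action rate for \eqref{ours}.

\medskip
{\bf Step 2. The front when $S$ does not diffuse}
\medskip

Let $\mathcal T=(1-\eta)q+\eta\,\mathcal I\phi_*$. The front will pass the point $x$ at about $\tau=\mathcal T(x)$.

\begin{lemma}\label{ode}
The equation $L_0S_0=F(\cdot,S_0)=:r_0$ has a solution $S_0\in\X_\alpha$ with $|S_0-1|\le C_\eta|y|^\kappa$ near $0$, such that

(i) $|r_0|\le C\alpha$ for $|y|\le\frac12$, $\ \|r_0\|_{1+\alpha}\le3^m$, and $\|r_0^\flat\|_{L^6(\Sp\times(0,\rho_0^{-2}))}=o(1)$;

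(ii) $1-C\ell^{-4}\le S_0/w\le2+C\ell^{-4}$ everywhere, and
\[
S_0^\flat/w^\flat=1+\1_{\{\tau<\mathcal T(x)\}}+O(\ell^{-4})\quad\text{if }|\tau-\mathcal T(x)|\ge C\varepsilon\eta|x|^2;
\]

(iii) $|S_0^\flat-E^\flat|\le Cm^{-2}$ on $\Sigma'$.
\end{lemma}

\begin{proof}
{\it Before ignition.} In terms of $Y=S_0^{1-a}$, the equation reads
\begin{equation}\label{Y}
\tfrac12y\cdot\nabla Y=\mu(Y-W),\qquad W=2V(1-S_0/E).
\end{equation}
For the moment replace $S_0$ in $W$ by $\max(Y,\eta^2)^{-1/(a-1)}$, and solve on $B$
\begin{equation}\label{Yint}
Y(y)=1-2\mu\int_0^1(W-1)(\lambda y)\,\lambda^{-1-2\mu}\,d\lambda.
\end{equation}
In the norm $\sup_B|y|^{-\kappa}|\cdot|$, the integral operator has norm at most $C/\eta$. The same is true with $\kappa'$ in place of $\kappa$. Also, $W$ is Lipschitz in $Y$ with constant $C_\eta\alpha$. The contraction principle gives a unique solution with $|Y-1|\le C_\eta|y|^\kappa$, and then $W=V+o(1)|y|^\kappa$. By \eqref{near} and $\phi_*^{(2)}=q$,
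\[
Y=1-(1-\eta)q-2\eta\int_0^1(\phi_*-q)(\lambda y)\frac{d\lambda}{\lambda^3}+O(\varepsilon\eta).
\]
On each ray, $Y$ therefore first takes the value $\eta^2$ at a point where $q=1+O(\eta)$. At that point $Y=1-\mathcal T+O(\varepsilon\eta)$, and so
\begin{equation}\label{front}
\mathcal T(y)=1+O(\varepsilon\eta).
\end{equation}
Up to that point the truncation is inactive and $\eta^2\le Y\le2$, so $|S_0-1|\le C_\eta\alpha$. For $|y|\le1/2$ we have $Y\ge1/2$, hence $|r_0|\le C\alpha$.

{\it Ignition.} Continue along the ray with the true equation \eqref{Y}. As long as $S_0\le3/2$, we have $W\ge2/5$, so $Y$ decreases and $\frac12y\cdot\nabla Y\le-1/4$. Since $Y>0$, $S_0$ reaches $3/2$ before $\log|y|$ has increased by $2\eta^2$.

{\it After ignition.} Fix $\omega\in\Sp$, and regard $s=S_0^\flat(\omega,\cdot)$ and $e=E^\flat(\omega,\cdot)$ as functions of $t$. Then
\[
\partial_ts=k(e-s),\qquad k=2\alpha V^\flat s^a/e.
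\]
By \eqref{far}, $7/5\le s\le2+\ell^{-4}$ from now until $t=0$. Thus $(4/3)^m\le k\le(5/2)^m$, which gives the bound on $\|r_0\|_{1+\alpha}$. On an interval of length $m^{-4}$, the oscillation of $e$ is at most $m^{-2}$. Variation of constants on such intervals shows that $|s-e|\le Cm^{-2}$ after a delay of $m^{-4}$. With \eqref{front}, this proves (ii) and (iii).

For $\tau\le2\rho_0^{-2}=1/(2\Lambda)$ this delay has elapsed, because $q\ge1/\Lambda$ on $\Sp$. There, $k$ varies by at most a fixed factor on intervals of length $m^{-4}$. Apply variation of constants to $\partial_t(e-s)=-k(e-s)+\partial_te$. For $\tau\le\rho_0^{-2}$ we get
\[
|r_0^\flat|=k|e-s|\le o(1)+\int_{t-m^{-4}}^tk(t)\exp\big(-ck(t)(t-t')\big)|\partial_te(t')|\,dt'.
\]
The integral is at most $C$ times the Hardy--Littlewood maximal function, in time, of $\1_{\{0<\tau<1\}}\partial_te$. The maximal inequality in $L^6$, homogeneity and \eqref{far} complete the proof of (i).
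\end{proof}

{\bf Step 3. Restoring the diffusion of $S$}

\begin{lemma}\label{visc}
Fix $m$. For small $d_0>0$, the equation $L_{d_0}S=F(\cdot,S)$ has a solution $S\in\X_\alpha$ that depends continuously on $(r,\theta,d_P,d_Q)\in\mathcal K\times\mathcal P$. Moreover, $\|S-S_0\|_\alpha\to0$ uniformly as $d_0\to0$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $m$, and $o(1)$ refers to $d_0\to0$. The pairs $(V^\flat,E^\flat)$ form a relatively compact set in $C(\overline\Sigma)$. On its closure, uniform convergence implies convergence in the norm $\sup_B|y|^{-\kappa'}|\cdot|$, by \eqref{near}. By \eqref{Yint} and continuous dependence for ordinary differential equations, $S_0^\flat\in C(\overline\Sigma)$ depends continuously on the pair. In particular, the functions $r_0^\flat$ are equicontinuous on $\overline\Sigma$.

Let $b=\partial_SF(\cdot,S_0)$. Then $b=\mu+O(|y|^\kappa)$ near $0$, and $|b|\le C\jy^{-2}$. Choose a smooth radial function $\bar b\ge b+c\jy^{-2}$, the same for the whole family, equal to $\alpha+\kappa'/2$ near $0$ and to $C|y|^{-2}$ near infinity. Let $G$ be the radial solution of $L_0G=\bar bG$ that equals $|y|^{\kappa'}$ near $0$. It is comparable to $w$ at infinity, and $|\Delta G|\le C|y|^{-2}G$. Hence, for a large fixed $R$ and small $d_0$,
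\begin{equation}\label{barrier}
(L_{d_0}-b)G\ge c\jy^{-2}G\qquad\text{for }|y|\ge R\sqrt{d_0}.
\end{equation}
The same inequality holds for $\jy G$. Put $G_0=G+d_0^{\kappa'/2}w$. We claim that, for $z\in\X_\alpha$ and small $d_0$,
\begin{equation}\label{apriori}
\sup\frac{|z|}{G_0}\le C\sup\frac{\jy^2|(L_{d_0}-b)z|}{G_0}.
\end{equation}
If not, there is a sequence with $d_0\to0$ along which the left side equals $1$ and the supremum on the right tends to $0$. Apply the maximum principle in $|y|\ge R\sqrt{d_0}$, using \eqref{barrier} and an arbitrarily small multiple of $\jy G$ at infinity. It shows that $\sup_{|y|\le R\sqrt{d_0}}|z|\ge cd_0^{\kappa'/2}$. A subsequence of $d_0^{-\kappa'/2}z(\sqrt{d_0}\,y)$ then converges to a nonzero solution, of polynomial growth, of
\[
-\Delta z+\tfrac12y\cdot\nabla z=(\mu-\alpha)z.
\]
This is impossible, since the eigenvalues are $0,\frac12,1,\dots$ and $\frac12<\mu-\alpha<1$. This proves \eqref{apriori}. As $L_{d_0}^{-1}b$ is compact on $\X_\alpha$, the Fredholm alternative shows that $L_{d_0}-b$ is invertible.

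Let $S_1=L_{d_0}^{-1}r_0$. By \eqref{duh}, equicontinuity and the bound $|r_0^\flat|\le C(|x|^2+\tau)^{-1-\alpha}$, we have $\|S_1-S_0\|_\alpha=o(1)$. Since $|r_0-\alpha|\le C|y|^\kappa$, formula \eqref{duh} also gives $|S_1-1|+|S_0-1|\le C(d_0+|y|^2)^{\kappa/2}$. As $\kappa'<\kappa$, these two bounds imply $|S_1-S_0|\le o(1)G_0$. For $S=S_1+z$ the equation becomes
\[
(L_{d_0}-b)z=F(\cdot,S_1+z)-F(\cdot,S_0)-bz.
\]
We have $G_0\le Cw$, and $|\partial_S^2F|\le C\jy^{-2}/w$ for $|S|\le4w$. By \eqref{apriori}, the contraction principle applies in a small ball for the norm $\sup|z|/G_0$. It gives a solution $z=o(1)G_0$, continuous in the data.
\end{proof}

{\bf Step 4. Reduction to a finite-dimensional problem}
\medskip

Choose $d_0$ so small that $w/2\le S\le3w$ and that $r'=F(\cdot,S)$ satisfies $\|r'-r_0\|_{1+\alpha}\le\alpha^2$. By \eqref{L0},
\begin{equation}\label{close}
\|L_0^{-1}r'-S_0\|_\alpha\le\alpha.
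\end{equation}
Lemma \ref{ode}(ii) gives $\|S_0-\sigma_*\|_{L^6(B)}\le C\eta^{1/6}+o(1)\le\delta/2$. With Lemma \ref{ode}(i), we conclude that $r'\in\mathcal K$. Thus all conditions in Definition \ref{K} reproduce themselves, and only \eqref{finite} remains.

Let $\Pi_P,\Pi_Q$ be the nearest point projections onto $[\ell^{-2},\eta^2]$ and $[\eta^2,M^{16}]$. Consider
\[
(r,\theta,d_P,d_Q)\mapsto\Big(r',\ \theta-\Theta,\ \Pi_P\big(d_P+M-U_P(0)\big),\ \Pi_Q\big(d_Q+\sqrt m+U_Q(0)\big)\Big).
\]
By \eqref{theta}, this continuous map sends $\mathcal K\times\mathcal P$ into itself. Its image is relatively compact, by Lemma \ref{lin} applied to the $U_i$ and to $S=L_{d_0}^{-1}r'$. Schauder's theorem gives a fixed point, which we consider from now on. It satisfies $r=r'$ and $\Theta=0$.

\medskip
{\bf Step 5. Final argument for Proposition \ref{profile}}
\medskip

We show that the last two components of the map point strictly inwards at the ends of their intervals. Let $\sigma=L_0^{-1}r$, so that $r^\flat=\partial_t\sigma^\flat$. By \eqref{close}, Lemma \ref{ode}(ii) holds for $\sigma$ as well.

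\medskip
{\bf 1. The ends $\ell^{-2}$ and $\eta^2$.} Let $d=\ell^{-2}$. We have $\int\chi_0r\gamma_d=O(\alpha)$ by Lemma \ref{ode}(i). Writing $r=L_0\sigma$ and integrating by parts, we find $\int(1-\chi_0)r\gamma_d=O(e^{-c\ell^2})$. By Lemma \ref{lin},
\begin{equation}\label{end1}
|L_d^{-1}r(0)|\le C\ell^{2K}<M\qquad(d=\ell^{-2}).
\end{equation}
Next let $d=\eta^2$. Integration by parts gives
\[
\bar r(d)=\alpha\int\sigma\gamma_d+d\int(\sigma-1)\Delta\gamma_d.
\]
Here $\Delta\gamma_d>0$ for $|y|\ge1/2$, and $|\sigma|\le3$. Locally uniformly, $\sigma\ge1-o(1)$ everywhere, $\sigma\to1$ for $|y|\le1/2$, and $\sigma\to2$ for $|y|\ge\rho_0$. Hence $\bar r(d)\ge c_\eta>0$, and
\begin{equation}\label{end2}
L_d^{-1}r(0)\ge c_\eta/\alpha-C_\eta>M\qquad(d=\eta^2).
\end{equation}
If $U_P(0)>M$, the fixed point equation forces $d_P=\ell^{-2}$, contradicting \eqref{end1}. If $U_P(0)<M$, it forces $d_P=\eta^2$, contradicting \eqref{end2}. Therefore $U_P(0)=M$.

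\medskip
{\bf 2. The concentration of $P$ depends on the direction.} Write $d=d_P$ and $z=\wt U_P^\flat$. Fix $0\le\chi_*\in C_c^\infty(1,2)$ with $\int2\chi_*(\rho)\,d\rho/\rho=1$, and let $\zeta(x)=\chi_*(|x|)\Upsilon(x/|x|)$. We claim that
\begin{equation}\label{angular}
\Big|\int z(x,0)\zeta\,dx\Big|\ge c\eta d.
\end{equation}
The function $\zeta_\tau=e^{d\tau\Delta}\zeta$ is orthogonal to radial functions. Since $\int\zeta=0$,
\begin{equation}\label{zeta}
|\Delta^j\zeta_\tau|\le C(1+|x|+\sqrt{d\tau})^{-4-2j},\qquad j=1,2.
\end{equation}
By \eqref{duh} and an integration by parts in $\tau$,
\[
\int z(x,0)\zeta\,dx=\int_0^\infty\!\!\int r^\flat\zeta_\tau=\int\sigma^\flat(x,0)\zeta\,dx+d\int_0^\infty\!\!\int\sigma^\flat\Delta\zeta_\tau.
\]
Insert the expansion of Lemma \ref{ode}(ii). Radial terms give zero. By \eqref{zeta}, the error $O(\ell^{-4})w^\flat$ contributes $O(\ell^{-4})$, and the layer $|\tau-\mathcal T|\le C\varepsilon\eta|x|^2$ contributes $O(\varepsilon\eta d)$. There remains $d\iint_{\{\tau<\mathcal T(x)\}}w^\flat\Delta\zeta_\tau$. Replacing $\zeta_\tau$ by $\zeta$ costs at most $Cd^2\int|x|^{4-2\alpha}\langle x\rangle^{-8}dx\le Cd^2$. Replacing $w^\flat$ by $1$ then costs $O(\alpha)$. Hence
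\[
\int z(x,0)\zeta\,dx=d\int\mathcal T\Delta\zeta\,dx+O(\varepsilon\eta d+d^2+\ell^{-4}).
\]
Since $\mathcal T$ is $2$-homogeneous and $q$ is orthogonal to $\Upsilon$ on $\Sp$,
\[
\int\mathcal T\Delta\zeta\,dx=\eta\,\big(6-l(l+1)\big)\int\chi_*(\rho)\rho^2\,d\rho\int_{\Sp}\Upsilon\,\mathcal I\phi_*\,d\omega.
\]
By \eqref{nonquad}, this is $\eta$ times a fixed nonzero number. As $\varepsilon$ is small and $\ell^{-2}\le d\le\eta^2$, \eqref{angular} follows.

\medskip
{\bf 3. The backward reaction feeds $Q$.} Keep this notation, and let $d_\infty=M^{16}$. We claim that
\begin{equation}\label{neg}
\bar r(d_\infty)\le-M^{-19}.
\end{equation}
By Lemma \ref{lin}, the norms of $z$ in $C^{1/2}(\overline\Sigma)$ and $W_6^{2,1}(\Sigma')$ are at most $M/10$. By Lemma \ref{ode}(iii), \eqref{hats}, \eqref{close} and $U_P(0)=M$, on $\Sigma'$ we have
\[
\sigma^\flat=\frac{2M}{M+z}+\xi,\quad|\xi|\le m^{-1/3},\qquad\partial_tz=d\Delta z+r^\flat+O(\alpha M).
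\]
Differentiate the first identity in $t$ and use the second. This gives
\begin{equation}\label{tail}
r^\flat=d\,g'(z)|\nabla z|^2-d\,\Delta\mathcal G(z)+(1-g(z))\partial_t\xi+O(\alpha M),
\end{equation}
where $\mathcal G'=g$ and $g(z)=2M/((M+z)^2+2M)$. For $|z|\le M/10$ we have $0<g<1$ and $g'\le-M^{-2}$.

The change of variables $x=\sqrt\tau\,y$ and the normalization of $\chi_*$ give
\[
\bar r(d_\infty)=\int_0^\infty\!\!\int r^\flat\,\Gamma\,dx\,d\tau,\qquad\Gamma=\tau^\alpha\gamma_{d_\infty\tau}(x)\chi_*(|x|).
\]
With a cut-off in time, write $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_1\ge0$ vanishes for $\tau\ge\tau_1$ and $\Gamma_2$ vanishes for $\tau\le\tau_1/2$. Since $|\partial_\tau\Gamma_2|\le Cd_\infty^{-3/2}\tau^{\alpha-5/2}$,
\[
\iint r^\flat\Gamma_2=\iint\sigma^\flat\partial_\tau\Gamma_2=O(M^{-24}).
\]
The function $\Gamma_1$ vanishes at $\tau=0$, and
\[
|\Gamma_1|+|\Delta\Gamma_1|\le C(1+d_\infty\tau)^{-3/2},\qquad|\partial_t\Gamma_1|\le Cd_\infty.
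\]
We test \eqref{tail} with $\Gamma_1$. After an integration by parts in time, the last two terms contribute $O(m^{-1/3}d_\infty)$, which is smaller than any power of $1/M$.

For the second term, homogeneity gives $z(x,\tau)=z(x/|x|,0)+O(M(\sqrt\tau+\alpha))$. Since $\Gamma_1$ is radial and compactly supported in $x$, we have $\int\mathcal G(z(x/|x|,0))\Delta\Gamma_1\,dx=0$. Therefore
\[
\Big|\iint\mathcal G(z)\Delta\Gamma_1\Big|\le CM\int_0^1\frac{\sqrt\tau+\alpha}{(1+d_\infty\tau)^{3/2}}\,d\tau\le CMd_\infty^{-5/4}=CM^{-19}.
\]

The first term in \eqref{tail} is nonpositive. For $1\le d_\infty\tau\le2$ we have $\Gamma_1\ge c\chi_*$. For these $\tau$, the Poincar\'e inequality on spheres and \eqref{angular} yield
\[
\Big(\int|\nabla z|^2\chi_*\,dx\Big)^{1/2}\ge c\Big|\int z(x,\tau)\zeta\,dx\Big|\ge c\eta d-CMd_\infty^{-1/2}\ge c\eta d.
\]
Collecting the terms and using $d\ge\ell^{-2}$, we obtain
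\[
\bar r(d_\infty)\le-c\eta^2\ell^{-6}M^{-18}+CM^{-19}.
\]
Since $M\ge\ell^7$, this proves \eqref{neg} for large $m$.

\medskip
{\bf 4. Conclusion.} As $M$ is a fixed power of $\log m$, Lemma \ref{lin} and \eqref{neg} give $L_{d_\infty}^{-1}r(0)<-\sqrt m$. If $U_Q(0)>-\sqrt m$, the fixed point equation forces $d_Q=d_\infty$, a contradiction. If $U_Q(0)<-\sqrt m$, it forces $d_Q=\eta^2$, contradicting \eqref{end2}. Thus \eqref{finite} holds, so $\wh P=U_P/M$ and $\wh Q=-U_Q/\sqrt m$. Put
\[
\Phi_S=S,\qquad\Phi_{C_j}=U_j,\qquad\Phi_P=U_P,\qquad\Phi_Q=-\nu U_Q,
\]
with diffusion coefficients $d_0,d_j,d_P,d_Q$. These functions are positive and comparable to $w$. They satisfy $L_{D_i}\Phi_i=(b_i-a_i)r$, where
\[
r=F(\cdot,S)=k_+\Phi_S^a\Phi_Q^\nu\prod\Phi_{C_j}^{c_j}-k_-\Phi_S^{a+1}\Phi_P\prod\Phi_{C_j}^{c_j+1},
\]
\[
k_+=2\alpha(\nu\sqrt m)^{-\nu}\prod U_j(0)^{-c_j},\qquad k_-=\alpha M^{-1}\prod U_j(0)^{-c_j-1}.
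\]
This is \eqref{prof}. Elliptic regularity shows that $\Phi$ is smooth, and Proposition \ref{profile} is proved. \hfill$\Box$

\section{Stability of the blowup profile up to finitely many directions}

In this section we prove Theorem \ref{stab}. From now on $m$ and the reaction are fixed.

Put $y=x/\sqrt\tau$, $s=-\log\tau$, $s_0=-\log T$, $\varphi=\tau^{-\alpha}v(y,s)$ and $h=\tau^{-1-\alpha}g(y,s)$. Since $f$ is homogeneous of degree $m$, the equation becomes
\[
\partial_sv=\mathcal Av+g,\qquad\mathcal A=\mathcal A_0+f'(\Phi),\qquad\mathcal A_0=D\Delta-\tfrac12y\cdot\nabla-\alpha.
\]
By Mehler's formula, $e^{s\mathcal A_0}$ is a strongly continuous semigroup on $C_0(\R^3)^N$, with $\|e^{s\mathcal A_0}\|\le e^{-\alpha s}$ and $\|\nabla e^{s\mathcal A_0}\|\le Cs^{-1/2}$. Since $|f'(\Phi)|\le C\jy^{-2}$, the Arzel\`a--Ascoli theorem shows that $f'(\Phi)e^{s\mathcal A_0}$ is compact for $s>0$. By Duhamel's formula, $e^{\mathcal A}-e^{\mathcal A_0}$ is a strong integral of compact operators, and hence is compact (see \cite[Appendix C]{EN}). So the spectrum of $e^{\mathcal A}$ in $\{|\lambda|>e^{-\alpha}\}$ consists of isolated eigenvalues of finite multiplicity.

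Choose $\beta\in(\alpha/2,\alpha)$ such that the circle $|\lambda|=e^{-\beta}$ avoids the spectrum, and let $\vartheta=\alpha-\beta$. The Riesz projection $\Pi$ for the exterior of this circle has finite rank and commutes with the semigroup. For some $c>0$ and all $s\ge0$,
\[
\|e^{s\mathcal A}(1-\Pi)\|\le Ce^{-(\beta+c)s},\qquad\|e^{-s\mathcal A}\Pi\|\le Ce^{(\beta-c)s}.
\]
By density, there is a linear map $\iota:{\rm ran}\,\Pi\to C_c^\infty(\R^3)^N$ with $\Pi\iota={\rm id}$. Let $\mathcal H$ be its range. Since $\|g(s)\|_\infty\le\|h\|_*e^{-\beta s}$, we may take the initial datum
\[
v(s_0)=-\iota\int_{s_0}^\infty e^{(s_0-s')\mathcal A}\Pi g(s')\,ds'.
\]
Its $C^1$ norm is at most $C\|h\|_*e^{-\beta s_0}$. With this choice,
\[
v(s)=e^{(s-s_0)\mathcal A}(1-\Pi)v(s_0)+\int_{s_0}^se^{(s-s')\mathcal A}(1-\Pi)g\,ds'-\int_s^\infty e^{(s-s')\mathcal A}\Pi g\,ds'.
\]
Hence $\|v(s)\|_\infty\le C\|h\|_*e^{-\beta s}$. Duhamel's formula for $\mathcal A_0$ on $[\max(s_0,s-1),s]$ gives the same bound for $\nabla v$. In the original variables, this is Theorem \ref{stab}. \hfill$\Box$

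\section{Proof of Theorem \ref{main}}

We treat the blowup region and the regular region by separate equations, as in the gluing method of \cite{DPW}.

\begin{proof}
Take the reaction and the profile of Proposition \ref{profile}, and assume $x_0=0$. Let $\chi_1,\chi_2$ be cut-offs with values in $[0,1]$, supported in $B(0,\varrho)$, such that $\chi_1=1$ near $0$ and $\chi_2=1$ on the support of $\chi_1$. We look for
\[
u=\chi_2(\bar u+\varphi)+\psi,\qquad\text{and set}\qquad\mathcal R=f(u)-\chi_2f(\bar u)-\chi_2f'(\bar u)\varphi.
\]
Then $u$ solves \eqref{system} provided that
\begin{align}
\varphi_t-D\Delta\varphi&=f'(\bar u)\varphi+\chi_1\mathcal R&&\text{in }\R^3\times(0,T),\label{in}\\
\psi_t-D\Delta\psi&=(1-\chi_1)\mathcal R+D[\Delta,\chi_2](\bar u+\varphi)&&\text{in }\Omega\times(0,T),\label{out}
\end{align}
with $\partial_{\mathbf n}\psi=0$. We prescribe $\psi(0)=\psi_0$.

Consider pairs with $\varphi,\nabla\varphi,\psi$ continuous, $\|\varphi\|_{**}\le1$ and $\|\psi\|_\infty\le\|\psi_0\|_\infty+1$. Given such a pair, evaluate $\chi_1\mathcal R$ and the right side of \eqref{out}. Define a new pair by solving \eqref{in} with Theorem \ref{stab}, and \eqref{out} with the Neumann heat semigroup.

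In the blowup region, Taylor's formula and $2\vartheta<\alpha$ give
\[
|\chi_1\mathcal R|\le C(\tau^{-1}+\tau^{-1+\alpha-2\vartheta})\le C\tau^{-1}.
\]
So the new $\varphi$ satisfies $\|\varphi\|_{**}\le CT^\vartheta$. In the regular region, $\bar u$ and $\nabla\bar u$ are bounded. The right side of \eqref{out} is therefore at most $C(\tau^{-m\vartheta}+\tau^{-1/2-\vartheta})\le C\tau^{-3/4}$. So the new $\psi$ satisfies $\|\psi\|_\infty\le\|\psi_0\|_\infty+CT^{1/4}$. The same estimates for differences give the Lipschitz constant $C(T^\vartheta+T^{1/4})$. For small $T$ there is a fixed point. The corresponding $u$ is bounded on $[0,T']$ for each $T'<T$, and hence is the classical solution with data $u_0=u(\cdot,0)$.

The function $\varphi(\cdot,0)$ is smooth, bounded by $T^{-\vartheta}$, and supported in $|x|\le C\sqrt T$. On that set $\bar u_i(\cdot,0)\ge cT^{-\alpha}$. Thus $0\le\bar u_i+\varphi_i\le2\bar u_i$ at $t=0$ when $T$ is small, which gives \eqref{data}. Moreover, $|u-\bar u|\le C\tau^{-\vartheta}$ in $\Omega$. This proves \eqref{asym}, and shows that every component blows up at $(0,T)$.

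Finally, multiply \eqref{in} by any cut-off that vanishes near $0$ and equals $1$ outside a small ball. The product of this cut-off and $\varphi$ solves a heat system with source $O(\tau^{-3/4})$, so it is bounded up to time $T$. Since $\psi$ is bounded, and $\bar u$ is bounded away from $0$, there is no other blowup point.
\end{proof}

\end{document}
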